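\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-Up}
\newtheorem*{example*}{Example}
\newtheorem*{convention*}{Convention}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\real}{Re}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
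\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tY}{\tilde Y}

\begin{document}

\title{The Hodge filtration and square-integrable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A pure Hodge module with strict support is determined by a variation of Hodge structure on a dense open set, but recovering its Hodge filtration normally takes a $V$-filtration or a resolution of singularities. Schnell and Yang \cite{SY} found a direct description of the lowest piece when the support is the whole manifold: it consists of the sections that are locally $L^2$ for the Hodge metric and Lebesgue measure. We describe \emph{every} piece of the Hodge filtration, for arbitrary support, again using only the Hodge metric and the Euclidean metric.

Let $X$ be a complex manifold, and let $\cM$ be a polarized pure Hodge module on $X$ with strict support $Y$ of dimension $n$. Choose a closed analytic subset $Z\subsetneq Y$ such that $U=Y\setminus Z$ is smooth and $\cM$ comes from a variation of Hodge structure $\cV$ on $U$. Let $h$ be the Hodge metric and $j:X\setminus Z\hookrightarrow X$ the inclusion. Hodge filtrations are increasing, and are shifted so that $F_0$ is the lowest nonzero piece.

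In local coordinates $x_1,\dots,x_N$ on $X$, a \emph{$\cD$-form} is a finite sum $\alpha=\sum_I\alpha_I\otimes\partial^I$, where the $\alpha_I$ are $\cV$-valued differential forms on $U$. Its differential, in the sense of currents on $U$, is
\[ D\alpha=\sum_I d\alpha_I\otimes\partial^I+\sum_{I,i}dx_i\wedge\alpha_I\otimes\partial_i\partial^I. \]
We say that $\alpha$ has \emph{level} $\le k$ if the $(p,q)$-part of each $\alpha_I$ takes values in $F_{k-|I|-n+p}\cV$, and that $\alpha$ is $L^2$ if each $\alpha_I$ is. If $\alpha$ is closed, of degree $n$ and level $\le k$, then
\[ \ev(\alpha)=\sum_I\alpha_I^{n,0}\cdot\partial^I \]
is killed by $\db$, and so is a holomorphic section of $F_k\cM$ away from $Z$.

\begin{mainthm}\label{thm:main}
For every $k$, restriction identifies $F_k\cM$ with the following subsheaf of $j_*(F_k\cM|_{X\setminus Z})$: the sections that are, near each point of $Z$, equal to $\ev(\alpha)$ for a closed $\cD$-form $\alpha$ of degree $n$ and level $\le k$ which is $L^2$ for $h$ and the Euclidean metric.
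\end{mainthm}

For $k=0$, such an $\alpha$ is just a holomorphic $n$-form with values in $F_0\cV$. For $Y=X$ this is \cite[Theorem A]{SY}. The next case is also concrete, because closedness expresses the $(n-1,1)$-part of $\alpha_0$ through the $\db\alpha_I$ with $|I|=1$. For $Y=X$, a holomorphic section $m$ of $F_1\cV$ extends to $F_1\cM$ if and only if, locally,
\[ m=u_0+\sum_{i=1}^n\nabla_{\partial_i}u_i,\qquad u_0\in L^2(F_1\cV),\quad u_i,\ \db u_i\in L^2(F_0\cV). \]
No pointwise condition can replace this one, and the condition on $\db u_i$ is needed.

\begin{example*}
Let $f=x_1^3+x_2^3$ and let $\cV$ be generated by $f^{-1/2}$, which is locally $L^2$. By \cite{Zh}, $F_1\cM=(x_1^2,x_2^2)f^{-3/2}$. Thus $m=x_1x_2f^{-3/2}$ is not in $F_1\cM$, although the two generators dominate it in every fibrewise norm. Now put $u_i=-2x_1x_2\overline{\partial_if}\,|df|^{-2}f^{-1/2}$. Then $v=m-\sum\partial_iu_i$ is homogeneous of bidegree $(-5/2,0)$, so $m=\sum\partial_i(u_i-2x_iv)$. Each $u_i-2x_iv$ is a bounded multiple of $f^{-1/2}$, hence locally $L^2$.
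\end{example*}

Suppose that $Y=X$. The generators of the Hodge filtration in level $k$ form the sheaf
\[ Q_k=\bigl(F_k\cM/F_{k-1}\cM\cdot F_1\cD_X\bigr)\otimes K_X^{-1}\quad\text{modulo torsion.} \]
After enlarging $Z$, its restriction to $U$ is a vector bundle, the cokernel of the Higgs field $T_U\otimes\gr_{k-1}\cV\to\gr_k\cV$. It carries the quotient of the Hodge metric.

\begin{maincor}\label{cor:mep}
Every $Q_k$ has the minimal extension property of \cite{HPS}. That is, for every embedded ball $B\hookrightarrow X$ centered in $U$ and every vector $v$ in the fibre of $Q_k$ at the center, there is $\sigma\in H^0(B,Q_k)$ with
\[ \sigma(0)=v\quad\text{and}\quad\frac1{\mu(B)}\int_B|\sigma|_h^2\,d\mu\le|v|_h^2. \]
\end{maincor}

The constant is optimal, as constant variations show. The case $k=0$ is in \cite[Corollary B]{SY}, where it comes from Nakano positivity. For $k>0$ the curvature formula gives only Griffiths positivity, which underlies the results of \cite{Br,PW}.

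Shentu and Zhao \cite{SZ1} proved the case $k=0$ of Theorem~\ref{thm:main} for singular $Y$. The $L^2$ descriptions of the underlying perverse sheaf in \cite{Zu,CKS87,KK,SZ2} use specially chosen complete metrics; see \cite{BSY} for a conditional filtered version with normal crossings. Davis, L\H{o}rincz and Yang \cite{DLY} describe the $V$-filtration of $\cO_X$, and through it the Hodge ideals, by poles of zeta functions.

Here is an outline of the proof. On a ball, $\cD$-forms of bounded level are ordinary forms with values in an auxiliary variation of Hodge structure, so the K\"ahler identities apply to them. For a suitable complete metric, closed $L^2$ forms are limits of forms decaying along $Z$, and Saito's theory controls those. We pass to the Euclidean metric by approximating it with complete metrics, following an idea of Ohsawa \cite{Oh}. This requires integration by parts across $Z$, which we prove by induction using Lipschitz stratifications.

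Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:proofs} contains the proofs.

\begin{convention*}
We use right $\cD$-modules. The variation $\cV$ is rational, polarized, and has quasi-unipotent local monodromy, as in \cite[Theorem 3.21]{Sa}. Lebesgue measure $\mu$ is scaled so that an $(n,0)$-form $u\,dx$ on $\C^n$ has squared norm $\int|u|^2d\mu$.
\end{convention*}

\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic forms}\label{ss:harm}
Consider a polarized complex variation of Hodge structure on a K\"ahler manifold of dimension $n$. Its flat hermitian form $S$ has sign $(-1)^j$ on the $j$-th Hodge bundle. A $(p,q)$-form with values in that bundle has \emph{level} $j+n-p$. A form is \emph{pure} if it has a single degree and a single level. We have $d=D'+D''$, where $D''=\db+\theta$ preserves the level and $D'$ lowers it by one; here $\theta$ is the Higgs field. These operators satisfy the K\"ahler identities \cite[\S\S2,7]{Zu}.

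For a pure form $u$ and a real function $\psi$, put
\begin{align*}
a_\psi&=\real\langle D''^*u,(\db\psi)^*u\rangle,& b_\psi&=\real\langle D''u,\db\psi\wedge u\rangle,\\
c_\psi&=\real\langle D'^*u,(\partial\psi)^*u\rangle,& e_\psi&=\real\langle D'u,\partial\psi\wedge u\rangle.
\end{align*}
If $u$ is smooth with compact support, then, as in \cite[Chapter 13]{De},
\begin{align}
\int\eta\bigl(|D''u|^2+|D''^*u|^2-|D'u|^2-|D'^*u|^2\bigr)&=a_\eta-b_\eta-c_\eta+e_\eta,\label{I}\\
\langle[\ddb\Psi,\Lambda]u,u\rangle&=a_\Psi+b_\Psi+c_\Psi+e_\Psi.\label{II}
\end{align}
The first is $\langle(\Delta''-\Delta')u,\eta u\rangle=0$. The second comes from the Jacobi identity $[D'',(\db\Psi)^*]+[D'^*,\partial\Psi]=[\ddb\Psi,\Lambda]$. For a complete metric, both extend to pure $u$ in the domain of $T=d+d^*$, provided that $\eta$, $\partial\eta$, $\partial\Psi$ and $\partial\db\Psi$ are bounded.

Call a metric \emph{hyperbolic} if it is complete and equal to $\ddb\varphi$ with $|\partial\varphi|$ bounded. Then \eqref{II} gives the estimate of \cite{DF,Gr}: $\|u\|\le C\|Tu\|$ in degrees $\ne n$. Hence $\Delta=T^2$ has spectrum in $\{0\}\cup[C^{-2},\infty)$, and harmonic forms are primitive of degree $n$. Let $P$ be the harmonic projection and $G$ the Green operator, and put
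\[ H=2D''^*G,\qquad \Pi=P+dH. \]
The operators $P,G,H$ preserve the level. As $\Delta=2\Delta''$ and $D'$ anticommutes with $D''^*$,
\begin{equation}\label{homotopy}
dH+Hd=1-P\ \text{ on }\Dom d,\qquad \|Hw\|^2\le2\langle Gw,w\rangle.
\end{equation}
The operator $\Pi$ sends forms of level $\le k$ to closed forms of level $\le k$. The norms of $G,H,\Pi$ are bounded in terms of $n$ and $\sup|\partial\varphi|$.

\subsection{A variation of Hodge structure on the ball}\label{ss:ball}
Let $B\subset\C^N$ be the unit ball and $\omega_e$ the Euclidean metric. Put $\varphi_B=-\log(1-|x|^2)$ and $\omega_B=\ddb\varphi_B$. The following construction is the one behind the Eichler--Shimura isomorphism.

Give $\C^{N+1}$ the standard form of signature $(1,N)$. The positive line spanned by $e(x)=e_0+\sum x_ie_i$ defines a polarized variation on $B$. Let $\cW$ be its $\nu$-th symmetric power. For $k\le\nu$, the sections $w_I=\partial^I(e(x)^\nu)$ with $|I|\le k$ are a frame of $F_k\cW$, and
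\[ dw_I=\sum_i dx_i\,w_{I+1_i},\qquad |w_I|^2\le C(1-|x|^2)^{\nu-2|I|}. \]
The bound follows from $|e(x)|^2=1-|x|^2$ and $|e_i|^2\le3/(1-|x|^2)$.

Take $\nu=2k+2n$. Then $\partial^I\mapsto w_I$ identifies $\cD$-forms of level $\le k$ with $\cV\otimes\cW$-valued forms of level $\le k$. It turns $D$ into $d$ and $\gr D$ into $D''$. The two norms are equivalent over compact subsets of $B$. Let $\omega'\ge0$ be a $(1,1)$-form on $U$. Since $\omega_e\le\omega_B\le(1-|x|^2)^{-2}\omega_e$, a $\cD$-form that is $L^2$ on $U\cap B$ for $\omega_e+\omega'$ becomes a $\cV\otimes\cW$-valued form that is $L^2$ for $\omega_B+\omega'$. By scaling, the same applies on the ball $B_r$ of radius $r$.

\subsection{Deligne's lattice and Hodge modules}

\begin{setup}\label{setup}
Take a point of $Z$ as the origin. After shrinking, rescaling and enlarging $Z$, we have $X=B_2$ and $Z=Y\cap\{f=0\}$, nowhere dense in $Y$. Let $\pi:\tY\to Y$ be a projective resolution, isomorphic over $U$, that principalizes the maximal ideal of $0$ and makes $E=\pi^{-1}(Z)=\bigcup E_a$ a simple normal crossing divisor.

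Choose an effective divisor $A$ with support $E$ such that $-A$ and all $-A-E_a$ are relatively very ample. Let $g_0$ and $g_a$ be tuples of holomorphic functions on $\tY$ that generate $\cO(-A)$ and $\cO(-A-E_a)$ and give relative embeddings. Add the tuple $x$ to this list, and scale each tuple so that $L_a=-\log|g_a|^2\ge1$. Put
\[ \varphi_Z=-\sum_a\log L_a,\qquad\omega_Z=\ddb\varphi_Z,\qquad\omega_c=\omega_e+\omega_Z. \]
\end{setup}

Metrics of this kind go back to Saper \cite{Sap}. We have
\[ \omega_Z=\sum_a\bigl(L_a^{-2}\,i\partial L_a\wedge\db L_a-L_a^{-1}\ddb L_a\bigr), \]
so $\omega_B+t\omega_Z$ is hyperbolic on $U\cap B$, uniformly for $0<t\le1$. In a chart where $E=\{s_1\cdots s_r=0\}$, put $L=-\log|s_1\cdots s_r|$ and $\omega_{\log}=\sum_{i\le r}|ds_i/s_i|^2+\sum_{i>r}|ds_i|^2$. The form $\omega_e-\ddb L_0$ is K\"ahler on $\tY$, and $\partial L_0-\partial L_a$ is $ds_a/s_a$ plus a smooth form. Therefore
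\begin{equation}\label{logcomp}
C^{-1}L^{-2}\omega_{\log}\le\omega_c\le C\omega_{\log}.
\end{equation}

Let $\cV^{>0}$ be Deligne's lattice on $\tY$ with residues in $(0,1]$. On a local Kummer cover with unipotent monodromy, any smooth invariant metric on the canonical extension gives a \emph{model metric} on $\cV$ and on $\gr\cV$. It is unique up to local equivalence. In suitable frames of $\cV^{>0}$ and $\gr\cV^{>0}$ it is equivalent to a diagonal metric with entries $\prod|s_i|^{2\beta_i}$, where $0<\beta_i\le1$. By the norm estimates of \cite{CKS86}, applied to $\cV$ and its dual, the Hodge and model metrics are mutually bounded up to powers of $L$.

Filter the complex $C^\bullet=\Omega^\bullet_{\tY}(\log E)\otimes\cV^{>0}\otimes\pi^*\cD_X$ by level. By \cite[Proposition 3.11]{Sa}, $R\pi_*C^\bullet[n]$ is the filtered direct image of the extension of $\cV$ by zero to $\tY$. This direct image is the mixed Hodge module $\cN=j_!j^{-1}\cM$, and it is strict by \cite[Theorem 2.14]{Sa}. Thus
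\begin{equation}\label{saito}
R^n\pi_*F_kC^\bullet=F_k\cN,\qquad R^q\pi_*F_kC^\bullet=0\quad(q\ne n).
\end{equation}
The module $\cN$ has no nonzero quotient supported in $Z$. The map $F_k\cN\to F_k\cM$ is onto, because morphisms of mixed Hodge modules are strict.

Let $\cC$ be the smooth Dolbeault resolution of $C^\bullet$. Its sections are $\cD$-forms, and they are locally $L^2$ for $\omega_c$ because $\beta_i>0$. Here and below, ``locally'' refers to the topology of $X$. By \eqref{saito} and Cartan's Theorem B, every element of $F_k\cM(B_r)$ is $\ev(\gamma)$ for a closed section $\gamma$ of $F_k\cC^n$ over $\pi^{-1}(B_r)$.

\begin{lemma}\label{lem:dolb}
There is $s>0$ with the following property. Let $a$ be a $D''$-closed element of degree $n$ in $\gr_k$ of the $\cD$-forms on $B_r$, and suppose that $e^{-s\varphi_Z/2}a$ is locally $L^2$ for $\omega_c$. Then $a=\gr\gamma+D''\beta$, where $\gamma$ is a closed section of $F_k\cC^n$ and $\beta$ is locally $L^2$ for $\omega_c$.
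\end{lemma}

\begin{proof}
Fix $b>2$. Consider the fine sheaves on $\tY$ of $\gr_kC^p$-valued $(0,q)$-forms $u$ such that $u$ and $\db u$ are $L^2$ with weight $\prod|\log|s_i||^b$. We use the Poincar\'e metric on the base, the model metric on $\gr\cV$, and smooth metrics on $\Omega^p(\log E)$.

These sheaves resolve $\gr_kC^p$. Indeed, the holomorphic $L^2$ sections are those of $\gr_kC^p$, since $0<\beta_i\le1$. After multiplication by $e^{-|s|^2}$, the weight has curvature exceeding minus the Ricci form by a positive multiple of the Poincar\'e metric. So H\"ormander's theorem on punctured polydisks gives exactness for $q>0$.

The differential of $\gr_kC^\bullet$ is holomorphic on the Kummer covers, hence bounded. So the total $L^2$ complex receives a quasi-isomorphism from $\gr_k\cC$. By \eqref{saito}, each of its classes of degree $n$ over $B_r$ comes from a closed section of $F_k\cC^n$.

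Finally, all the metrics involved agree up to powers of $L$, and $e^{-\varphi_Z}\ge L/C$. For $b$ large, the sections of this complex are therefore locally $L^2$ for $\omega_c$. For $s$ large, $a$ is such a section.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $\mathcal F$ be a coherent sheaf supported on $Y$, with no nonzero local sections supported in dimension $<n$. A sequence of sections of $\mathcal F$ that converges away from $Z$ converges everywhere to a section of $\mathcal F$.
\end{lemma}

\begin{proof}
Locally there is a finite projection $Y\to\Delta^n$. The direct image of $\mathcal F$ is torsion-free, so it embeds locally in a free sheaf. By the maximum principle, holomorphic functions that converge off the image of $Z$ converge everywhere. The sections of a coherent subsheaf form a closed subspace.
\end{proof}

This applies to $F_k\cM$ and to $Q_k$. Note also that $\ev$ is a differential operator. So a sequence of closed forms that converges as currents on $U$ has $\ev$ converging away from $Z$.

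\subsection{A pairing with values in distributions}
For $\cD$-forms $\alpha,\alpha'$ and a test function $\chi$ on $X$, put
\[ \Theta(\alpha,\alpha')=\sum_{I,J}S(\alpha_I\wedge\overline{\alpha'_J})\,\partial^I\db^J\chi,\qquad \cS(\alpha,\alpha')(\chi)=\int_U\Theta(\alpha,\alpha'). \]
This is modelled on the distribution-valued polarizations of Sabbah and Schnell; see \cite[\S3]{DLY}. For $n$-forms, the integral is bounded by a constant times the product of the $L^2$ norms for \emph{any} hermitian metric on $U$, with a constant independent of that metric. Direct computation gives
\[ d\Theta(\beta,\alpha')=\Theta(D\beta,\alpha')\pm\Theta(\beta,D\alpha'). \]
Cut off with functions of $\varphi_Z$, whose gradient is bounded for $\omega_c$. We obtain
\begin{equation}\label{exactnull}
\cS(D\beta,\alpha')=0\quad\text{if $D\alpha'=0$ and $\beta,D\beta,\alpha'$ are locally $L^2$ for $\omega_c$.}
\end{equation}

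\begin{lemma}\label{lem:pair}
For closed sections $\gamma,\gamma'$ of $\cC^n$, the distribution $\cS(\gamma,\gamma')$ depends only on $m=\ev\gamma$ and $m'=\ev\gamma'$. Denote it by $\cS_\cM(m,m')$. For each $\chi$, the number $\cS_\cM(m,m')(\chi)$ is continuous in $m,m'\in F_k\cM(B_r)$.
\end{lemma}

\begin{proof}
By \eqref{exactnull}, $\cS$ descends to a pairing on $\cN$. It is $\cD_X$-linear in the first argument and conjugate-linear in the second. A germ $\zeta$ in the kernel of $\cN\to\cM$ is killed by a power of $f$. So each $\cS(\zeta,\zeta')$ is supported in $\{f=0\}$, and is killed by a power of $\bar f$. The germs $\zeta'$ with $\cS(\zeta,\zeta')=0$ therefore form a submodule with quotient supported in $Z$. That quotient is zero, which proves the first claim.

The closed sections of $F_k\cC^n$ over $\pi^{-1}(B_r)$ form a Fr\'echet space on which $\cS$ is continuous. By Lemma~\ref{lem:closed}, $\ev$ maps it continuously onto $F_k\cM(B_r)$. Now apply the open mapping theorem.
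\end{proof}

\subsection{Radial metrics}\label{ss:radial}
Call a form \emph{minimal} if it is a limit of smooth forms with compact support in $U$, in the norm $\|u\|+\|du\|$. We say that \emph{Stokes holds} on an open subset of $Y$ if every $\cV$-valued form $u$ with relatively compact support in it, and with $u,du\in L^2$ for $\omega_e$, is minimal. This property is local on $Y$, and it passes from $\cV$ to $\cV\otimes\cW$.

Put $\tau=\log|x|^2$, $\Phi=-\log(-\tau)$ and $\omega_\Phi=\ddb\Phi$. Let $0<\epsilon\le1$. Let $\rho:(-\infty,0]\to(0,1]$ be smooth and nondecreasing, with bounded derivative. Define
\[ \omega_{\rho,\epsilon}=\ddb\varphi(\tau),\qquad\varphi'=\rho\varphi_B'+\epsilon\Phi'. \]
This metric is hyperbolic on $B\setminus\{0\}$, uniformly in $\rho$ and $\epsilon$. The same holds for $\omega_{\rho,\epsilon}+t\omega_Z$ on $U\cap B\setminus\{0\}$, uniformly in $0<t\le1$. Let $G_t$ be the Green operator of the latter. Put $\lambda=|\partial\Phi|^2=\Phi''/\varphi''$, computed on $B$.

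\begin{lemma}\label{lem:radial}
Suppose that Stokes holds on $Y\cap B\setminus\{0\}$. Use the metric $\omega_{\rho,\epsilon}$, with coefficients in $\cV$ or $\cV\otimes\cW$. Then $T$ is self-adjoint on $\{u:u,du,d^*u\in L^2\}$, its kernel lies in degree $n$, and it has a bounded Green operator $G$. The following hold with $C$ independent of $\rho$ and $\epsilon$.
\begin{enumerate}
\item The identities \eqref{I} and \eqref{II} hold for pure $u\in\Dom T$, under the same boundedness conditions.
\item $\|\lambda^{1/2}u\|\le C\|Tu\|$ for $u\in\Dom T$ of degree $>n$.
\item $\langle Gw,w\rangle\le C\min(\|w\|^2,\|\lambda^{-1/2}w\|^2)$ in degrees $>n$. If $w$ has compact support in $U\cap B\setminus\{0\}$, then $\langle G_tw,w\rangle_t\to\langle Gw,w\rangle$ as $t\to0$.
\end{enumerate}
\end{lemma}

For isolated singularities and constant coefficients, estimates like (2) are in \cite{PS}.

\begin{proof}
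The metric is complete at $0$ and along $\partial B$. So every $u$ with $u,du\in L^2$ is minimal, and $T$ is self-adjoint.

Identify the $L^2$ spaces for different $t$ by pointwise isometries that preserve bidegrees and tend to the identity as $t\to0$. For $v_t=(T_t+i)^{-1}w$, the forms $v_t,dv_t,d^*v_t$ are bounded. Any weak limit $v$ therefore lies in $\Dom T$ and solves $(T+i)v=w$. Moreover $\|v_t\|^2=\operatorname{Im}\langle w,v_t\rangle\to\|v\|^2$. So the resolvents converge strongly. By the uniform spectral gap, so do the Green operators and the harmonic projections.

Given $u\in\Dom T$, put $u_t=(T_t+i)^{-1}(T+i)u$. Then $u_t\to u$ and $T_tu_t\to Tu$. The quantity $\|T_tu_t\|^2$ is additive over pure components. So the pure components $u_l$ of $u$ lie in $\Dom T$, and $\sum\|Tu_l\|^2\le\|Tu\|^2$. If $u$ is pure, we may replace $u_t$ by its corresponding component. This does not increase $\|T_tu_t\|$, so the convergence stays strong. Every term of \eqref{I} and \eqref{II} then converges, which gives (1).

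On $B$, the eigenvalues of $\omega_\Phi$ are $\lambda$ in the radial direction and $\Phi'/\varphi'$ in the others. We have $\Phi'/\varphi'\ge\lambda$, because $\varphi_B''/\varphi_B'=(1-e^\tau)^{-1}\ge|\tau|^{-1}=\Phi''/\Phi'$. On $U$, therefore, $n-1$ eigenvalues equal $\Phi'/\varphi'$, and the last lies in $[\lambda,\Phi'/\varphi']$. In an eigenframe, $[\omega_\Phi,\Lambda]$ acts on $dz_I\wedge d\bar z_J$ by the sum of the eigenvalues indexed by $I\cap J$ minus the sum of those outside $I\cup J$. In degrees $>n$ this is at least $\lambda$. So \eqref{II} gives $\|\lambda^{1/2}u\|^2\le C\|\lambda^{1/2}u\|\|Tu\|$ for pure $u$, and (2) follows.

Applying (2) to $u=Gw$, for which $\|Tu\|^2=\langle Gw,w\rangle$, completes the proof of (3).
\end{proof}

The proof uses nothing about $\omega_Z$ except uniform hyperbolicity. So the lemma holds whenever $Z$ is defined near $\bar B$ by a tuple $g$ with $|g|^2\le1/e$: take $\varphi_Z=-\log(-\log|g|^2)$. We may then have $0\in U$.

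\subsection{Lipschitz stratifications}

\begin{thm}[\cite{Mo}; see also {\cite[\S1]{Pa}}]\label{thm:lip}
A germ of a complex analytic set $\Sigma$ has a finite complex analytic stratification with the following property. Every tangent vector to a stratum extends locally to a Lipschitz vector field on $\Sigma$ that is tangent to all strata. Such vector fields have bi-Lipschitz local flows that preserve the strata.
\end{thm}

\section{Proofs}\label{sec:proofs}

The following technical statement is proved in \S\ref{ss:stokes}.

\begin{prop}\label{prop:tech}
Let $Y$ be an analytic set of pure dimension $n$, and let $\cV$ be defined on a smooth dense Zariski open subset $U=Y\setminus Z$.
\begin{enumerate}
\item Stokes holds on $Y$.
\item Near a point of $Z$, every closed $\cV$-valued $L^2$ form of degree $n$ and level $\le k$ is the constant term of a closed $L^2$ $\cD$-form of level $\le k$. Here $L^2$ refers to $\omega_e$.
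\end{enumerate}
\end{prop}

For projective varieties and constant coefficients, (1) is conjectured in \cite{GL}, and proved there for isolated singularities in degrees other than $n-1$ and $n$.

\subsection{Proof of Corollary \ref{cor:mep}}
We assume Theorem~\ref{thm:main} and Proposition~\ref{prop:tech}. By Montel's theorem and Lemma~\ref{lem:closed}, it is enough to treat smaller concentric balls. So we may suppose that everything is defined near $\bar B$.

The $L^2$ sections of $Q_k$ on $B$ form a Hilbert space, again by Lemma~\ref{lem:closed}. For a holomorphic section $\xi$ of $Q_k^*$ near $0$, let $\|\xi\|_*$ be the norm of the functional $\sigma\mapsto\xi(\sigma)(0)$. By duality, it suffices to prove
\begin{equation}\label{goal}
|\xi(0)|\le\mu(B)^{1/2}\|\xi\|_*.
\end{equation}
We use the metric $\omega_{\rho,\epsilon}$ with $\rho=e^{b\tau}$, where $b$ will be large. Put $y=n\tau$ and $z=e^y$. In this proof, primes denote derivatives in $y$. The measure $\mu$ pushes forward to $\mu(B)e^ydy$.

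\textbf{Step 1.} We prove a weighted inequality. As in \cite{Bl,GZ}, the weights solve an ordinary differential equation. Fix $y_0\ll0$ and a small $\delta>0$, and put $z_0=e^{y_0}$ and $y_1=y_0-\delta$. Let $\chi(y)$ equal $1$ for $y\le y_1$, vanish for $y\ge y_0$, and be linear in between. Define
\[
\begin{aligned}
\eta&=\frac{z(z-1-y)}{(1-z)^2},&\quad p&=\eta+\frac z{1-z}&&\text{for }y\ge y_0,\\
\eta&=\eta(y_0)e^{y-y_0},& p&=\eta+(1-\chi)\frac{z_0}{1-z_0}&&\text{for }y\le y_0.
\end{aligned}
\]
Then $0<\eta\le\frac12$, and $\eta=\frac12+O(y)$ near $y=0$. Put
\[ r_1=\frac{(p-\eta')^2}{4(1-\eta)},\quad r_2=\frac{(p+\eta')^2}{4\eta},\quad r_3=\frac{(p-\eta')^2}{4\eta},\quad R=p'-r_1-r_2. \]
For $y>y_0$ we have $p+\eta'=2\eta/(1-z)$ and $p-\eta'=2(1-\eta)z/(1-z)$, which gives $R=0$. For $y<y_1$ we have $p=\eta'=\eta$, so again $R=0$. In between, $R=z_0/(\delta(1-z_0))+O(1)$ as $\delta\to0$, and this is positive.

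Let $u\in\Dom T$ be pure of degree $n+1$, with $D''u=0$. Take $\Psi'=p$. By \eqref{I} and \eqref{II},
\[ \int\eta|D''^*u|^2=\int\eta\bigl(|D'u|^2+|D'^*u|^2\bigr)+\langle[\ddb\Psi,\Lambda]u,u\rangle-a_{\Psi-\eta}-c_{\Psi+\eta}-e_{\Psi-\eta}. \]
Put $\varpi=1$ for $y\ge y_1$ and $\varpi=\eta$ for $y<y_1$. Write $u=\sum u_{IJ}\,dz_I\wedge d\bar z_J$ in a unitary coframe with $dz_1$ radial. Estimating the last three terms by $|st|\le cs^2+t^2/4c$, with $c=1-\eta,\ \eta,\ \eta$ respectively, gives
\[ \int\varpi|D''^*u|^2\ge\int|\partial y|^2\sum_{I,J}R_{IJ}|u_{IJ}|^2. \]
With $\vartheta=\varphi''/\varphi'$, the coefficients are
\[ R_{IJ}=\begin{cases}R&1\in I\cap J,\\ p\vartheta-r_2&1\in I\setminus J,\\ p\vartheta-r_1-r_3&1\in J\setminus I,\\ 2p\vartheta-p'-r_3&1\notin I\cup J.\end{cases} \]

All of them are nonnegative wherever $\vartheta\ge\max(p',r_1+r_3)/p$. The formulas above bound this ratio by $1/|y|+C(y_0,\delta)$. On the other hand, $\vartheta\ge1/|y|+b/2n$ wherever $\epsilon\Phi'\le\rho\varphi_B'$. Fix $b\ge2nC(y_0,\delta)$. Then all $R_{IJ}\ge0$ outside a ball that shrinks to $0$ as $\epsilon\to0$. Inside that ball, $R_{IJ}|\partial y|^2\ge-Cy^2e^y\lambda$. Lemma~\ref{lem:radial}(2) now yields
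\begin{equation}\label{sharp}
\int R|\partial y|^2\sum_{1\in I\cap J}|u_{IJ}|^2\le\int\varpi|D''^*u|^2+o(1)\|Tu\|^2\qquad(\epsilon\to0).
\end{equation}

\textbf{Step 2.} Let $\xi^\sharp$ be the section of the $k$-th Hodge bundle that is $h$-dual to $\xi$. Put
\[ \kappa=\mu(B)^{-1}e^{-y}q(y)\,\xi^\sharp\,dx, \]
where $q$ is a real test function on $(-\infty,y_1)$ with integral $1$. Since $\xi^\sharp$ is orthogonal to the image of $\theta$, we have $D''^*\kappa=0$. For the metric $\omega_{\rho,\epsilon}+t\omega_Z$ it follows that $\kappa=P_t\kappa+D''^*(2D''G_t\kappa)$. Taking weak limits as $t\to0$, we obtain
\[ \kappa=\alpha+D''^*u,\qquad\|\alpha\|^2\le\langle\alpha,\kappa\rangle,\qquad\|Tu\|^2\le2\|\kappa\|^2. \]
Here $\alpha$ is closed of level $k$, and $u$ is as in Step 1. The norm $\|\kappa\|$ does not depend on the metric.

Let $\sigma$ be the image of $\alpha^{n,0}/dx$ in $Q_k|_U$. It is holomorphic and $L^2$, so it extends over $0$. Near a point of $Z$, lift $\alpha$ to a $\cD$-form $\hat\alpha$ by Proposition~\ref{prop:tech}(2). Then $\sigma$ is the image of $\ev\hat\alpha$, which lies in $F_k\cM$ by Theorem~\ref{thm:main}. So $\sigma\in H^0(B,Q_k)$, and $\|\sigma\|\le\|\alpha\|$. The mean value property gives $\langle\alpha,\kappa\rangle=\xi(\sigma)(0)$. Hence $\|\alpha\|\le\|\xi\|_*$.

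\textbf{Step 3.} Choose a holomorphic section $v$ of $\gr_k\cV$ near $0$ with $|v(0)|=1$ and $\xi(v)(0)=|\xi(0)|$. Let $M$ be the supremum of $|v|$ on $\{y\le y_0\}$. Then
\[ |\xi(0)|=\langle\chi v\,dx,\kappa\rangle=\langle\chi v\,dx,\alpha\rangle+\langle\db\chi\wedge v\,dx,u\rangle. \]
The first term is at most $M(\mu(B)z_0)^{1/2}\|\xi\|_*$ in absolute value. For the second, note that
\[ \int_{y_1<y<y_0}\frac{\chi'^2}{R}|v|^2d\mu\le M^2\mu(B)\bigl(1-z_0+O(\delta)\bigr)\le M^2\mu(B) \]
if $\delta$ is small. Apply Cauchy--Schwarz and \eqref{sharp}, with $D''^*u=\kappa-\alpha$, and let $\epsilon\to0$. We get
\[ |\xi(0)|\le M\mu(B)^{1/2}\bigl((1+z_0^{1/2})\|\xi\|_*+\|\eta^{1/2}\kappa\|\bigr). \]
We have $\|\eta^{1/2}\kappa\|^2\le C\int q^2dy$, which can be made arbitrarily small by spreading out $q$. Letting $y_0\to-\infty$ now proves \eqref{goal}.\qed

\subsection{Proof of Theorem \ref{thm:main}: first half}
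We show that $L^2$ forms give sections of $F_k\cM$. Since $\cM$ has strict support, we may enlarge $Z$ and work in Set-Up~\ref{setup}. We start with the metric $\omega_c$.

\begin{prop}\label{prop:complete}
Let $\alpha,\alpha'$ be closed $\cD$-forms on $B$, of degree $n$ and level $\le k$, that are locally $L^2$ for $\omega_c$. Then
\begin{equation}\label{good}
\ev\alpha,\ \ev\alpha'\in F_k\cM(B)\quad\text{and}\quad\cS(\alpha,\alpha')=\cS_\cM(\ev\alpha,\ev\alpha').
\end{equation}
\end{prop}

\begin{proof}
Call a form \emph{elementary} if it is $\gamma+D\beta$, where $\gamma$ is a closed section of $F_k\cC^n$, the form $\beta$ has level $\le k$, and $\beta,D\beta$ are locally $L^2$. Elementary forms satisfy \eqref{good}, by \eqref{exactnull}. By Lemmas~\ref{lem:closed} and~\ref{lem:pair}, so do their local $L^2$ limits. It is therefore enough to show that a closed, locally $L^2$ form $\alpha$ of level $\le k$ on a ball is such a limit on every smaller concentric ball. We use induction on $k$; for $k<0$ we have $\alpha=0$.

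\textbf{Step 1.} On a slightly smaller ball $B_r$, use coefficients in $\cV\otimes\cW$ and the hyperbolic metric with potential $\varphi=\varphi_{B_r}+\varphi_Z$. Consider, in degree $n+1$, the estimate
\[ \|u\|\le C(\|D''u\|+\|D''^*u\|), \]
with norms and adjoint taken for a weight $e^{-s\varphi-\psi}$. It holds for $s=0$ and $\psi=0$. Adding a function with small gradient to the exponent changes the two operators, after conjugation, by small bounded operators. So it holds for $0\le s\le s_0$ and $\psi=0$. For $s\ge s_0$ it follows from the Bochner--Kodaira--Nakano identity $\Delta''=\Delta'+s$. Perturbing once more, we find $C$ and $\delta>0$ such that it holds for all $s\ge0$ and all
\[ \psi=\psi_R=\delta\min(\varphi+R,0). \]

Let $a$ be a $D''$-closed $n$-form of level $k$ in $L^2(e^{-s\varphi})$. Put $\chi_R=\min(\max(\varphi+R,0),1)$. By the estimate, we can solve $D''\eta_R=\db\chi_R\wedge a$ in level $k$ with weight $e^{-s\varphi-\psi_R}$. Since $\psi_R=0$ on the support of $\db\chi_R$, the norm of $\eta_R$ tends to $0$ as $R\to\infty$. So the $D''$-closed forms $\chi_Ra-\eta_R$ lie in $L^2(e^{-(s+\delta)\varphi})$ and converge to $a$ in $L^2(e^{-s\varphi})$.

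Start from $s=0$ and the level $k$ component $a$ of $\alpha$, and repeat this finitely many times. We obtain forms $a_j$ that satisfy the hypothesis of Lemma~\ref{lem:dolb} and converge to $a$ locally in $L^2$ on $B_r$.

\textbf{Step 2.} Write $a_j=\gr\gamma_j+D''\beta_j$. Pass to a still smaller ball, with its own hyperbolic metric and its own $\cW$. There $PD''\beta_j=0$, so the level $k$ component of $P(\alpha-\gamma_j)$ is $P(a-a_j)$, which tends to $0$. By \eqref{homotopy},
\[ \alpha=\gamma_j+dH(\alpha-\gamma_j)+P(a-a_j)+\alpha_j, \]
where $\alpha_j$ is harmonic of level $\le k-1$. The induction hypothesis applies to $\alpha_j$.
\end{proof}

\begin{prop}\label{prop:euclid}
Suppose that Stokes holds on $Y\cap B\setminus\{0\}$.
\begin{enumerate}
\item Statement \eqref{good} holds for closed $\cD$-forms of degree $n$ and level $\le k$ that are $L^2$ on $B$ for $\omega_e$.
\item Use $\omega_B$ and coefficients in $\cV$ or $\cV\otimes\cW$. Every closed $L^2$ form $\alpha$ of degree $>n$ and level $\le k$ is $d\beta$, with $\beta$ of level $\le k$ and $\|\beta\|\le C\|\alpha\|$.
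\item Proposition~\ref{prop:tech}(2) holds at $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha$ be closed, of degree $\ge n$ and level $\le k$, and $L^2$ for $\omega_B$. By \S\ref{ss:ball}, this covers both (1) and (2). Fix $\delta>0$. Put $\chi=\min(\max(\Phi+R,0),1)$, with $R$ so large that $\alpha$ has norm at most $\delta$ on $\{\chi<1\}$. By hypothesis and completeness along $\partial B$, there is a smooth form $u$ with compact support in $U\cap B$ such that
\[ \|u-\chi\alpha\|+\|du-d\chi\wedge\alpha\|\le\delta. \]
Let $u'$ be the part of $u$ of level $\le k$. Using the metric $\omega_{1,\epsilon}+t\omega_Z$, put
\[ \tilde\alpha=\Pi u'=\Pi(u'-u)+u-H\,du. \]
This form is closed, has level $\le k$, and is locally $L^2$ for $\omega_c$.

Write $du=w_1+w_2$, where $w_1$ is the restriction of $d\chi\wedge\alpha$ to the support of $u$. We have $|d\chi|\le C\lambda^{1/2}$. So for $\omega_{1,\epsilon}$ with $\epsilon$ small, $\|\lambda^{-1/2}w_1\|+\|w_2\|\le C\delta$. By \eqref{homotopy} and Lemma~\ref{lem:radial}(3),
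\[ \|\tilde\alpha-u'\|\le C\delta \]
in the new metric, once first $\epsilon$ and then $t$ are small. We may also arrange that $\epsilon,t\le\delta$, that $u'$ has norm at most $\|\alpha\|+C\delta$ in the new metric, and that one metric serves for two given forms $\alpha,\alpha'$.

As $\delta\to0$, we have $\tilde\alpha\to\alpha$ in $L^2$ on compact subsets of $U\cap B$. In degree $n$ we also have $\cS(\tilde\alpha,\tilde\alpha')\to\cS(\alpha,\alpha')$: compare $\tilde\alpha$ with $u'$ in the new metric, and $u'$ with $\alpha$ in $\omega_B$. So (1) follows from Proposition~\ref{prop:complete} and Lemmas~\ref{lem:closed} and~\ref{lem:pair}. In degrees $>n$ we have $\tilde\alpha=dH\tilde\alpha$, and a weak limit of $H\tilde\alpha$ proves (2).

For (3), let $K$ be the complex of germs at $0$ of $\cD$-forms with $\alpha,D\alpha\in L^2$ for $\omega_e$. Applying (2) on small balls shows that $F_kK$ is exact in degrees $>n$. Put $K_i=K/(\partial_1,\dots,\partial_i)$. There are exact sequences of complexes
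\[ 0\to F_{k-1}K_{i-1}\xrightarrow{\ \partial_i\ }F_kK_{i-1}\to F_kK_i\to0. \]
By induction on $i$, each $F_kK_i$ is exact in degrees $>n$, and its closed elements of degree $n$ lift to closed elements of $F_kK_{i-1}$. Finally, $K_N$ is the complex of $\cV$-valued forms.
\end{proof}

The first half of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:euclid}(1) once we know Proposition~\ref{prop:tech}(1).

\subsection{Integration by parts across $Z$}\label{ss:stokes}
We prove Proposition~\ref{prop:tech}(1) by induction on $n$, the case $n=0$ being trivial. The claim is local, can be checked on each local branch of $Y$, and becomes stronger when $Z$ is enlarged. So we work near $0$ in Set-Up~\ref{setup}, with $Y$ irreducible and $\cM$ the Hodge module that extends $\cV$.

\textbf{Step 1.} \emph{Stokes holds on a punctured neighborhood of $0$.}
The Higgs field is bounded for the Poincar\'e metric \cite{Sc}, hence for $\omega_{\log}$. Since $\pi$ is projective, finitely many charts adapted to $E$ cover $\pi^{-1}(0)$, with coordinates that are quotients of holomorphic functions on $X$. So there are holomorphic functions $f_1,\dots,f_r$, not identically zero on $Y$, such that near $0$
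\[ |\theta(v)|\le C\sum_j|df_j(v)/f_j|\qquad(v\in TU). \]
Re-embed $X$ by the graph of $(f_j)$, so that the $f_j$ become coordinates. This changes $\omega_e$ by a bounded factor. Let $\Sigma$ be the union of the hyperplanes $\{f_j=0\}$, the hypersurface $\{f=0\}$, and finitely many hypersurfaces whose intersection is $Y$. Stratify $\Sigma$ by Theorem~\ref{thm:lip}.

A point $x\in Z\setminus\{0\}$ near $0$ lies on a stratum of positive dimension. Choose an affine function $l$ that vanishes at $x$ and is a submersion on that stratum. Near $x$ there are stratified Lipschitz vector fields $v_1,v_2$ with $dl(v_1)=1$ and $dl(v_2)=i$. Their flows preserve each component of $\Sigma$, hence also $Y$ and $Z$.

The Lipschitz function $df_j(v_i)$ vanishes on the hyperplane $\{f_j=0\}$, so it is $O(|f_j|)$. Thus $\theta(v_i)$ is bounded, and parallel transport along the flows distorts $h$ by a bounded factor. Near $x$, the data $(Y,U,\cV,h)$ are therefore bi-Lipschitz equivalent to the product of a square with their restriction to $\{l=0\}$.

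Such an equivalence preserves the domain of $d$ and the class of minimal forms. Embed the square in a torus. A compactly supported form with $u,du\in L^2$ is the limit of its Fourier series in the graph norm. Its Fourier coefficients lie in the domain of $d$ on the slice, so they are minimal by induction. This proves Step 1.

After rescaling, Lemma~\ref{lem:radial} and Proposition~\ref{prop:euclid} are now available.

\textbf{Step 2.} \emph{A closed $L^2$ form $\alpha$ of degree $n$ near $0$ becomes minimal after multiplication by a cutoff function with small support.}
Lift $\alpha$ to a closed $\cD$-form $\hat\alpha$ by Proposition~\ref{prop:euclid}(3). Let $\psi$ be a $\cV$-valued $(n-1)$-form with small support and $\psi,d\psi\in L^2$. Then $D\psi$ is a closed $L^2$ $\cD$-form with $\ev(D\psi)=0$. So $\cS(D\psi,\hat\alpha)=0$, by Proposition~\ref{prop:euclid}(1). Testing against a function equal to $1$ near the support of $\psi$ gives
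\[ \int_U S(d\psi\wedge\bar\alpha)=0. \]
Now use the standard criterion, obtained by taking adjoints twice: a compactly supported $u$ with $u,du\in L^2$ is minimal if and only if
\begin{equation}\label{crit}
\int_U dS(\psi\wedge\bar u)=0\quad\text{for all $\psi$ with $\psi,d\psi\in L^2$.}
\end{equation}

\textbf{Step 3.} \emph{For $\omega_B$, every $u\in\Dom d$ of degree $>n$ is a graph limit of forms that vanish near $0$. These can be taken closed if $u$ is closed.}
Take $\chi=\min(\max(\Phi+R,0),1)$, which vanishes for $\tau\le\tau_0=-e^R$. Choose $\rho$ equal to a small constant $c$ for $\tau\le\tau_0-1$ and to $1$ for $\tau\ge\tau_0$, with $0\le\rho'\le2$. Put $\epsilon=c^2$. For the metric $\omega_{\rho,\epsilon}$, define
\[ \eta=d^*G(d\chi\wedge u),\qquad\zeta=d^*G(d\chi\wedge du). \]
Then $d(\chi u-\eta)=\chi\,du-\zeta$. By Lemma~\ref{lem:radial}(3), the norms of $\eta$ and $\zeta$ are at most $C$ times those of $u$ and $du$ on the support of $d\chi$.

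Let $c\to0$. On compact subsets of $B\setminus\{0\}$, the term $\epsilon\omega_\Phi$ becomes negligible. Relative to $\omega_B$, the remaining metric has $n-1$ eigenvalues equal to $\rho$ and one in $[\rho,3]$. It multiplies the $L^2$ density of $dz_I\wedge d\bar z_J$ by the product of the eigenvalues outside $I\cup J$, divided by the product of those in $I\cap J$. In degrees $>n$, this factor is at least $1/3$ everywhere, and at least $1/c$ where $\tau<\tau_0-1$.

So $\eta$ and $\zeta$ have weak limits that vanish near $0$ and obey the same bounds for $\omega_B$. Letting $R\to\infty$ proves Step 3.

\textbf{Step 4.} Steps 1 and 3 prove Stokes in degrees $>n$. Let $u$ have degree $n$ and compact support in $Y\cap B$. By Step 3, $du$ is a limit of closed forms $v_j$ that vanish near $0$. By Proposition~\ref{prop:euclid}(2), $du-v_j=d\beta_j$ with $\beta_j\to0$. The forms $u-\beta_j$ are closed near $0$, so they are minimal by Steps 1 and 2. They converge to $u$ in the graph norm, so $u$ is minimal. In degrees $<n$, the forms $\psi$ in \eqref{crit} have degree $\ge n$ and may be cut off, so \eqref{crit} holds. This proves (1).

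By (1), a form with $u,du\in L^2$ off an enlarged set $Z$ has the same differential on the original $U$. So (2) follows from Proposition~\ref{prop:euclid}(3).\qed

\subsection{Proof of Theorem \ref{thm:main}: second half}
Let $m$ be a germ of $F_k\cM$ at $0\in Z$. By the last remark, we may again work in Set-Up~\ref{setup}. Write $m=\ev\gamma$, where $\gamma$ is a closed section of $F_k\cC^n$ over a neighborhood of $\bar B$. As a form with values in $\cV\otimes\cW$, it is $L^2$ for the metrics $\omega_t=\omega_B+t\omega_Z$, $0<t\le1$. These are hyperbolic and mutually quasi-isometric.

The harmonic projection $\alpha_t=\gamma-dH_t\gamma$ is closed, has level $\le k$, and satisfies $\ev\alpha_t=m$. We claim that its norm does not depend on $t$. Let $\alpha_t^l$ be its component of level $l$. Since $P_t$ preserves levels and kills exact forms, $\alpha_t^l=P_t\alpha_1^l=\alpha_1^l-dH_t\alpha_1^l$. These forms are primitive and pure. The Hodge--Riemann relations and integration by parts for a complete metric therefore give
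\[ \|\alpha_t^l\|_{\omega_t}^2=\Bigl|\int S(\alpha_t^l\wedge\overline{\alpha_t^l})\Bigr|=\Bigl|\int S(\alpha_1^l\wedge\overline{\alpha_1^l})\Bigr|=\|\alpha_1^l\|_{\omega_1}^2. \]

Along a sequence $t\to0$, the forms $\alpha_t$ thus converge weakly on compact subsets of $U\cap B$ to a form $\alpha$ that is $L^2$ for $\omega_B$. It is closed, has level $\le k$, and satisfies $\ev\alpha=m$. On $B_{1/2}$ it is a $\cD$-form that is $L^2$ for the Euclidean metric. This completes the proof.\qed

\end{document}
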